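# Ejecting horseshoes without losing entropy: generic aperiodic classes of positive entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonatti and Shinohara showed how to eject a horseshoe from a chain recurrence class by a $C^1$-small perturbation, in a way that can be repeated. We give an ejection mechanism that can be repeated indefinitely while the entropy stays bounded below at a fixed scale. Consequently, in every dimension at least three, locally $C^1$-generic diffeomorphisms have minimal, uniquely ergodic, expansive aperiodic classes whose entropies fill an interval. This answers a problem of Buzzi, Crovisier and Fisher.

## 1. Introduction

Let $M$ be a closed manifold. An *aperiodic class* of $f\in\mathrm{Diff}^1(M)$ is a chain recurrence class without periodic points. A property of the class of a hyperbolic periodic point is *viral* [B] if it is robust and if arbitrarily small perturbations create a different class, arbitrarily near the first, with the same property.

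**Known results.**

- Bonatti and Díaz [BD1] found open sets in which generic diffeomorphisms have aperiodic classes. These classes are adding machines. Bonatti, Crovisier, Díaz and Gourmelon [BCDG] obtained such classes from a viral property.
- Bonatti and Shinohara [BS2] eject a finite circuit of flexible periodic orbits from a partially hyperbolic class in dimension three. Their main theorem says that a certain condition $(\ell)$ is viral, and so yields aperiodic classes generically. It gives no lower bound on the entropy ejected.
- In [BS3] they use this to construct generic aperiodic classes that are minimal and expansive, or minimal and not uniquely ergodic, or transitive and not minimal, or uniquely ergodic and not transitive.
- Buzzi, Crovisier and Fisher [BCF] obtain infinitely many *homoclinic* classes with entropy bounded below. Their horseshoes lie in small neighbourhoods of periodic orbits, so this entropy need not pass to limits.

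Problem 1.10 of [BCF], described there as a major question, asks: *for a generic $f\in\mathrm{Diff}^1(M)$, does the entropy vanish on aperiodic classes?* To our knowledge it has remained open. The answer is no.

**Theorem A.** *Let $\dim M\ge3$ and $h_0>0$. There are a nonempty open set $\mathcal U\subset\mathrm{Diff}^1(M)$ and a residual set $\mathcal R\subset\mathcal U$ with the following property. For every $f\in\mathcal R$ and every $h\in[0,h_0]$, some aperiodic class of $f$ is conjugate to a minimal, uniquely ergodic subshift of entropy exactly $h$. If $\dim M\geq4$, these classes can be taken partially hyperbolic, with a splitting $E^{cs}\oplus E^u$ and $\dim E^{cs}=3$.*

The proof rests on a new ejection theorem (Theorem B), which gives a viral property carrying a prescribed amount of entropy (Corollary C). These strengthen the conclusions of [BS2], but our viral property is different from $(\ell)$: it relies on homoclinic tangencies. We do not decide whether positive entropy can occur under $(\ell)$ itself.

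**Method.** We confine the unstable manifolds of the new horseshoe to a thin ribbon that avoids the old class. When the ribbon has widened, we fold it onto the stable direction at a point where the stable and unstable spaces make a small angle. Exponentially many folds are needed, but together they form a single shear of bounded slope. The size of the perturbation therefore does not depend on their number.

Several ideas are borrowed. Avoiding obstacles along a curve, and spreading an isotopy over many homothetic fundamental domains, come from [BS1, BS2]. Robust tangencies from a blender and a fold come from [BD2]. Linearizing a subhorseshoe of large entropy is in the spirit of [ACW], and removing hyperbolicity by small rotations goes back to [M].

**Conventions.** Until the end of §8, $M$ is a Riemannian 3-manifold. Charts and discs are $C^1$. A *small perturbation* is an arbitrarily $C^1$-small one. A *homothety* is a map $x\mapsto\lambda x+p$ with $\lambda>0$. Time is reversed with respect to [BS2], so our horseshoes have two unstable directions. We fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

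## 2. Seeds and the ejection theorem

A *trap* of $f$ is a compact set $N$ each point of which has a positive iterate in $\operatorname{int}N$. A point *escapes* if its forward orbit meets $N$. The escaping points form an open invariant set.

**Lemma 1.** *(a) If a compact set $Z$ escapes, then $N$ is a trap and $Z$ escapes for every $g$ that is $C^0$-close to $f$. (b) If one point of a chain recurrence class escapes, all of its points do.*

*Proof.* Part (a) is compactness. By compactness there is also $m$ such that every sufficiently fine pseudo-orbit starting in $N$ is back in $N$ within $m$ steps. Let $x$ escape and let $y$ lie in its class. A fine periodic pseudo-orbit through $x$ and $y$ enters $N$, so it is in $N$ at most $m$ steps after $y$. Letting the jumps tend to zero shows that $y$ escapes. ∎

Write points of $\mathbb R^3$ as $(x,s)$ with $x=(u,t)$, and call $t$ the *height*. Put
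$$I=[-1,1],\qquad B=[-4,4]^2\times I,\qquad \delta=10^{-4},\qquad K=10^{10}.$$
We use three *auxiliary letters* $+,-,c$, with functions and intervals
$$\zeta_\pm(t)=\frac{5t\mp2}{3},\qquad \zeta_c(t)=4t^2,$$
$$T_+=[-0.9,1.7],\qquad T_-=[-1.7,0.9],\qquad T_c=[-0.9,0.9].$$

**Definition.** A *seed* $\mathfrak S$ of $f$ consists of a chart on a neighbourhood of $B$, a trap $N$, positive integers $P,n$, reals $\Lambda,\sigma>0$, and numbers $u_i,s_i\in[-\frac14,\frac14]$. The index $i$ runs over the *regular letters* $1,\dots,n$ and the auxiliary letters. Put $F=f^P$, put $T_i=[-3/\Lambda,3/\Lambda]$ for regular $i$, and let
$$U_i=u_i+[-3/\Lambda,3/\Lambda],\qquad V_i=U_i\times T_i\times I .$$
We require the following.

- **(S0)** $n>K$, $Kn<\Lambda$, $Kn\Lambda\sigma<1$, and the $U_i$ are pairwise disjoint.
- **(S1)** The closure of $B\setminus\bigcup V_i$ escapes, and $F(V_i)\subset\operatorname{int}B$. The set $f^j(V_i)$ misses $N$ for $0\le j<P$ and misses $B$ for $0<j<P$.
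- **(S2)** For regular $i$ and $(X,s)\in[-3,3]^2\times I$,
$$F\big((u_i,0)+X/\Lambda,\ s\big)=\big(X+e_i(X,s),\ s_i+\sigma(s+e_i'(X,s))\big),$$
where $\|e_i\|_{C^1},\|e'_i\|_{C^1}<\delta$. The fixed point of $F$ in $V_1$ has non-real eigenvalues.
- **(S3)** For auxiliary $i$, the map $(U,t,s)\mapsto F(u_i+U/\Lambda,t,s)$ on $[-3,3]\times T_i\times I$ is at $C^1$-distance less than $\delta$ from $(U,t,s)\mapsto(U,\zeta_i(t),s_i)$.

For fixed data these conditions are open in $f$. The *capacity* of the seed is
$$\operatorname{cap}(\mathfrak S)=\frac1P\log\frac nK ,$$
and its *mesh* is the largest diameter of the sets $f^j(V_i)$, $0\le j<P$.

By (S2), the regular boxes carry a horseshoe of $F$ conjugate to the full shift on $n$ symbols. Let $\Gamma(\mathfrak S)$ be its $f$-orbit. It is contained in
$$\Omega(\mathfrak S)=\bigcup_{0\le j<P}f^j(\Omega^0),\qquad \Omega^0=\bigcap_{l\in\mathbb Z}F^l\Big(\bigcup_i V_i\Big).$$
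By (S1), the sets $f^j(V_i\cap\Omega^0)$ form a clopen partition $\mathcal P(\mathfrak S)$ of $\Omega(\mathfrak S)$, and all periods in $\Omega(\mathfrak S)$ are multiples of $P$.

**Lemma 2.** *$\Omega(\mathfrak S)$ is a union of chain recurrence classes.*

*Proof.* By (S1), $N\cup B$ is also a trap. Points of $\Omega(\mathfrak S)$ escape to $N\cup B$ but not to $N$. By Lemma 1 the same holds throughout any class $C$ meeting $\Omega(\mathfrak S)$. By compactness, points of $C$ enter $B$ within a bounded time. Thus every orbit in $C$ visits $B$ at arbitrarily negative times. Since it does not escape to $N$, it lies in $\bigcup V_i$ at every $P$-th step from then on. ∎

**Definition.** Let $\mathfrak S,\mathfrak S'$ be seeds of $g$. We say that $\mathfrak S'$ *refines* $\mathfrak S$ if $P'=\ell P$ and the letters of $\mathfrak S'$ can be identified with distinct words $w=w_0\dots w_{\ell-1}$ in the letters of $\mathfrak S$ so that:

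- **(R1)** $g^{jP}(V'_w)\subset\operatorname{int}V_{w_j}$ for $0\le j<\ell$;
- **(R2)** the words are permutations of one another;
- **(R3)** none of the words occurs in a concatenation of two of them, except as its prefix or suffix.

This is an open condition on $g$, and it implies $\Omega(\mathfrak S')\subset\Omega(\mathfrak S)$.

**Theorem B (ejection).** *Let $\mathfrak S$ be a seed of $f$, let $0<h_1<h_2<\operatorname{cap}(\mathfrak S)$, and let $\eta>0$. Let $V$ be a neighbourhood of the chain recurrence class containing $\Gamma(\mathfrak S)$. Every $C^1$-neighbourhood of $f$ contains a diffeomorphism with a seed $\mathfrak S'$ refining $\mathfrak S$ such that*
$$h_1<\operatorname{cap}(\mathfrak S')<h_2,\qquad P'>1/\eta,\qquad \operatorname{mesh}(\mathfrak S')<\eta,\qquad \Omega(\mathfrak S')\subset V .$$

**Corollary C.** *For every $h>0$, the following property of the class of $p$ is viral: $p$ is homoclinically related to $\Gamma(\mathfrak S)$ for some seed $\mathfrak S$ of capacity greater than $h$.*

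*Proof.* The property is robust. Apply Theorem B with $h_1=h$ and with $1/\eta$ larger than the period of $p$. By Lemma 2, the class of $\Gamma(\mathfrak S')$ lies in $V$ and does not contain the continuation of $p$. ∎

In §§3–5 we fix a seed $\mathfrak S$ of $f$ and a number $\theta>0$. We make finitely many small perturbations and keep the name $f$. In particular $\mathfrak S$ remains a seed.

## 3. An accessible branch with a small angle

By (S1), a small change $\tilde F$ of $F$ near the $V_i$ is realized by a small change of $f$: precompose $f$ with a cut-off of $F^{-1}\tilde F$. So we may assume that $F$ is $C^\infty$ in the chart near the $V_i$.

Let $D=\{|x|\le2\}$, so that $V_i\subset \operatorname{int}D\times I$. A point $z$ *follows* a word $y$ if $F^j(z)\in V_{y_j}$ for $0\le j<|y|$. A *branch* with word $y$ is a smooth map $(A,b):D\times I\to\operatorname{int}(D\times I)$ such that $(A(x,s),s)$ follows $y$ and
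$$F^{|y|}(A(x,s),s)=(x,b(x,s)).$$
The points $(A(x,s),s)$ form its *tube*, and their images form its *slab*.

Every letter $i\ne c$ has a branch with tube $V_i\cap F^{-1}(D\times I)$, and the rest of $V_i$ escapes. By (S2) and (S3) these branches are uniformly hyperbolic. They preserve graphs over $D$ of slope at most $1/100$ forwards, and graphs over $I$ of slope at most $1/100$ backwards. The same holds for slope $1/10$.

Hence the points following a sequence $\omega\in\{-,+\}^{\mathbb N}$ form a graph $W^s_\omega$ over $I$, which depends $C^1$-continuously on $\omega$. By (S3), its heights are within $2\delta$ of
$$\tfrac25\sum_{j\ge0}\omega_j(3/5)^j. \tag{1}$$
Let $W$ be the local unstable manifold of the fixed point in $V_n$, taken as a graph over $D$. Put $\Sigma=F(W\cap V_c)$.

A *$u$-curve* is a graph in $B$ over $u\in[-1,1]$ with Lipschitz constant at most $1/100$. Its heights vary by at most $0.02$. For auxiliary $i$ and $u\in U_i$, put
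$$\hat F_i(u,t,s)=F(u,r_i(t),s),$$
where $r_i$ is the nearest-point retraction onto $T_i$. By (S3), $\hat F_i$ expands the $u$-coordinate along any $u$-curve $\gamma$, and the part of the image over $[-1,1]$ is again a $u$-curve. We call it the *$i$-image* of $\gamma$. If the heights of $\gamma$ lie in $T_i$, it is a true image under $F$.

By (1), a leaf $W^s_\omega$ has heights within $2\delta$ of $[-0.2,1]$ if $\omega_0=+$, and within $2\delta$ of $[-1,0.2]$ if $\omega_0=-$. Thus:

> (∗) If a $u$-curve meets $W^s_\omega$, all its successive images along $\omega$ are true images.

**Lemma 3.** *$\Sigma$ is tangent to some $W^s_\omega$ at a point interior to both.*

*Proof.* If a $u$-curve has heights in $[-0.9,0.9]$, then so does its $+$-image or its $-$-image. Iterating, such a curve meets some $W^s_\omega$.

For $t\in T_c$, let $\gamma_t\subset W$ be the $u$-curve of constant height $t$. The $c$-images of these curves cover $\Sigma\cap\{|u|\le1\}$. The $c$-image of $\gamma_0$ has heights near $0$, so $\Sigma$ meets some leaf. All such intersections are interior, because $\Sigma\subset\operatorname{int}B$ and points of $\partial\Sigma$ have $|u|>2$ or $t>3$.

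Order the letters by $-<+$. By compactness there is a lexicographically least $\omega$ such that $W^s_\omega$ meets $\Sigma$. Since $t\ge-\delta$ on $\Sigma$, we have $\omega\ne-^\infty$.

Suppose that $\omega=y{+}{-}^\infty$ for a finite word $y$. Take a $u$-curve in $\Sigma$ meeting $W^s_\omega$. By (∗) and (1), its image along $y$ is a true image with heights within $0.03$ of $-0.2$. The $-$-image of that curve is a true image with heights within $0.06$ of $1/3$, so it meets a leaf. Then $\Sigma$ meets a leaf whose sequence begins with $y-$, contradicting minimality.

So $\omega$ contains infinitely many $+$, and is a limit of smaller sequences. A transverse intersection would persist for those sequences. ∎

Let $y$ be a long prefix of this $\omega$. After a small smooth perturbation of $F$ inside $V_c$, the surface $\Sigma$ meets $W^s_{y+^\infty}$ transversally at a point $F(z)$, with $z\in W\cap\operatorname{int}V_c$, at a Riemannian angle whose tangent is less than $\theta$. This perturbation changes neither $W$ nor the leaves.

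**Lemma 4.** *There is a path in $W$ from $z$ to $\partial W$ all of whose points other than $z$ escape.*

*Proof.* For $t\in T_c$, let $p(t)\in\gamma_t$ be the point that the maps $\hat F_i$ carry, along the word $cy$, to a point with $u=1$. It is unique, hence continuous in $t$.

Each $p(t)$ escapes. Indeed, its true orbit agrees with its $\hat F$-orbit until, for some letter $i$ of the word, it has $u\in U_i$ and height outside $T_i$. If this never happens, it reaches $u=1$. In both cases it reaches $B\setminus\bigcup V_i$.

Let $t_0$ be the height of $z$. By (∗), the images of $\gamma_{t_0}$ along the words $cy+^j$, $j\ge0$, are true images. Their heights are within $0.03$ of $1$, so they meet no box except $V_+$. By expansion, every point of the segment $(z,p(t_0)]$ of $\gamma_{t_0}$ eventually leaves $V_+$, and so escapes.

Follow this segment, then the path $p(t)$ for $t_0\le t\le0.9$, and then increase the height with $u$ fixed until reaching $\partial W$. ∎

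**Proposition 5.** *There are a branch $*$ with word $n^kcy+^j$ and finitely many obstacle tubes, each the preimage of a set (disc)$\times I$ under a branch $n^l$ with $l\ge0$, such that:*

- *(a) The tubes of $1,\dots,n-1,*$ and the obstacle tubes are pairwise disjoint. The closure of the rest of $D\times I$ escapes.*
- *(b) For the branches $1,\dots,n-1,*$, the quantities $\|DA\|$, $\|Db\|$ and $\|\partial_xA\|\,\|(\partial_xA)^{-1}\|\,|\partial_sb|$ are at most $1/50$.*
- *(c) Along any orbit segment of $*$, take a plane of slope at most $1/10$ over $x$ at the start, and a line of slope at most $1/10$ over $s$ at the end. Transported to the time just after $c$, they make an angle with tangent less than $\theta$.*

*Proof.* Apply the inclination lemma at the fixed point in $V_+$. For large $j$, the point $z$ is interior to a small disc $Z\subset W$ that follows $cy+^j$ and is mapped onto a graph over $D$ of slope less than $1/100$. Its boundary escapes. Lines of slope at most $1/10$ at the end pull back, on $F(Z)$, to lines close to the tangent of $W^s_{y+^\infty}$ at $F(z)$. Fix such a large $j$.

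Let $Y$ be the union of $Z$, $\partial W$ and the path of Lemma 4. The non-escaping points of $W\setminus\operatorname{int}Z$ form a compact set disjoint from $Y$. Take a compact smooth neighbourhood of this set that misses $Y$, and fill in its holes. Since $Y$ is connected and contains $\partial W$, we obtain finitely many disjoint discs missing $Y$. Let $\Delta_1,\Delta_2,\dots$ be their projections to $D$.

As $k\to\infty$, the images of the discs $D\times\{s\}$ under the branch $n^k$ converge to $W$ in $C^1$. So for large $k$ the disc $Z$ continues to these images and defines the branch $*$. Property (c) holds for large $k$.

For this branch, (S2) gives
$$\partial_xA=O((2/\Lambda)^k),\qquad (\partial_xA)^{-1}=O((2\Lambda)^k),\qquad \partial_sb=O((2\sigma)^k).$$
The inclination lemma gives $|\partial_sA|,\|\partial_xb\|\le1/100$ for large $k$. Since $8\sigma<1$, this proves (b) for $*$. For regular letters, (b) follows from (S0) and (S2).

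Enlarge each rectangle $U_i\times T_i$ slightly to a smooth disc, and let $V_i^+$ be its product with $I$. The obstacle tubes are:

- the sets $V_i^+$ for auxiliary $i$;
- the preimages of $V_i^+$, $i\ne n$, under $n^l$ for $1\le l<k$;
- the preimages of the sets $\Delta_i\times I$ under $n^k$.

For large $k$ all the tubes in (a) are disjoint. Consider a point in the closure of the rest. If it leaves the tube of $n$ before time $k$, it escapes. Otherwise it arrives at time $k$ close to the compact escaping set obtained from $W$ by removing the interiors of $Z$ and of the filled discs. So it escapes if $k$ is large. ∎

## 4. Product systems

**Definition.** A *system* consists of a trap $N$, a chart near $D\times I$, a finite alphabet, and finitely many discs in $\operatorname{int}D$, called *obstacles*. From now on $D$ may be any disc and $I$ any compact interval. Each letter $i$ has a time $P_i\geq 1$ and $C^1$ embeddings $A_i:D\to\operatorname{int}D$ and $b_i:I\to\operatorname{int}I$. Its tube is $A_i(D)\times I$ and its slab is $D\times b_i(I)$. We require:

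- **(M1)** $f^{P_i}(A_i(x),s)=(x,b_i(s))$.
- **(M2)** The discs $A_i(D)$ and the obstacles are pairwise disjoint. If $E$ is the closure of their complement in $D$, then $E\times I$ escapes.
- **(M3)** The $j$-th iterate of tube $i$ misses $N$ for $0\le j<P_i$, and misses all tubes for $0<j<P_i$.

The slabs are then pairwise disjoint. For a word $v=v_1\dots v_l$, write $A_v=A_{v_1}\cdots A_{v_l}$ and $b_v=b_{v_l}\cdots b_{v_1}$. Besides changing the coordinates $x$ and $s$ separately, we use two operations.

*Perturbing.* Any small change of the maps $A_i,b_i$ is realized by a small change of $f$. Precompose $f$ with a diffeomorphism supported near the tubes; by (M3) it acts only once along each letter. By Lemma 1, the result is a system with the same obstacles.

*Inducing.* Call a finite set of words a *code* if no word is a prefix of another, and no nonempty proper suffix of a word either is a prefix of a word or begins with a word. The words of a code are the letters of a new system. Its obstacles are the discs $A_y(\Delta)$ and $A_{yi}(D)$, where $y$ is a proper prefix of a word (possibly empty), $\Delta$ is an old obstacle, and $yi$ is not a prefix of a word. The code condition gives (M3).

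**Lemma 6.** *In a suitable chart, the branches $1,\dots,n-1,*$ form a system with the following properties.*

*(a) Put $\lambda=1/\Lambda$. For words $v$ of length $l$ in $1,\dots,n-1$,*
$$\|DA_v\|\le C(2\lambda)^l,\qquad \|(DA_v)^{-1}\|\le C(2/\lambda)^l,\qquad C^{-1}(\sigma/2)^l\le|b_v'|\le C(2\sigma)^l. \tag{2}$$
*The constant $C$ is uniform under small perturbations.*

*(b) There is $j_0$ such that, at each point of the slab of $*$, the images under $Df^{-j_0}$ of $\partial_s$ and of the $x$-plane make an angle with tangent less than $\theta$.*

*Proof.* We construct two invariant $C^1$ foliations.

A branch pulls back a line $dx'=v'\,ds'$ to the line $dx=v\,ds$, where
$$v=\partial_sA+\frac{\partial_sb}{1-\partial_xb\cdot v'}\,\partial_xA\,v' .$$
Using a partition of unity, choose a smooth line field on $D\times I$ of slope at most $1/10$ with two properties. It is vertical near $\partial D\times I$. Near each branch tube and each obstacle tube, it is the pullback of the vertical field by the corresponding branch.

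Now repeatedly replace the field on the branch tubes by its pullback. Every field so obtained is smooth and has slope at most $1/10$. The operation is a uniform contraction. On first derivatives it is affine, with linear part of norm at most
$$4\|\partial_xA\|\,|\partial_sb|\,\|(\partial_xA)^{-1}\|<1 .$$
By the fibre contraction theorem [HP], the fields converge in $C^1$ to an invariant field. All tubes, including the obstacle tubes, are unions of its leaves.

Similarly, a branch pushes a plane $ds=\omega\,dx$ to the plane $ds'=\omega'\,dx'$, where
$$\omega'=\partial_xb+\frac{\partial_sb}{1-\omega\cdot\partial_sA}\,\omega\,\partial_xA .$$
The slabs are disjoint. Choose a smooth foliation by graphs over $D$ that is horizontal near $D\times\partial I$ and is the image of the horizontal foliation near each slab. Between the slabs, use convex combinations of graphs, so that slopes stay below $1/10$. Repeatedly replace the foliation on the slabs by its image. On first derivatives of the plane field, the linear part of this operation has norm at most $4\|\partial_xA\|<1$. So the plane fields converge in $C^1$. The limit is invariant, and it is integrable because the Frobenius condition passes to $C^1$ limits.

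Each leaf of one foliation meets each leaf of the other exactly once, transversally. This gives a $C^1$ chart satisfying (M1) and (M2). Condition (M3) follows from (S1), since the intermediate returns of tube $*$ lie in $V_n\cup V_c\cup V_\pm$ and do not follow $n^kc$.

By (S2), estimates (2) hold with $1.1$ in place of $2$. Hence they hold with $C=1$ and with room to spare for words of one fixed large length, and this persists under perturbation. Part (b) is Proposition 5(c). ∎

In every system derived from this one, each letter is a word in the letters of $\mathfrak S$. Points of its tube that are not in $D\times\partial I$ follow this word through the interiors of the boxes $V_i$.

## 5. Flat systems

A point $e$ in a chart is *$\theta$-pinched* if there are $j\ge0$, $\kappa_1,\kappa_2>0$ and $\vartheta\in(0,\theta)$ such that $Df^{-j}(e)$ sends the vectors
$$\kappa_1\partial_u,\qquad \kappa_1\partial_t,\qquad \vartheta^{-1}(\kappa_2\partial_s-\kappa_1\partial_t)$$
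to a basis whose Gram matrix has eigenvalues in $(\frac12,2)$. This condition is open in $(f,e)$. It is preserved by positive rescalings of $x$ and $s$. It also passes from a point to its image along any letter for which $A_i$ and $b_i$ are homotheties.

Let $\mathbb D$ be the closed unit disc, and call the line $t=0$ the *axis*. A system is *$\theta$-flat* if:

- **(F1)** All its maps have the form $A_i(x)=\lambda_ix+(p_i,0)$ and $b_i(s)=\mu_is+q_i$, with $\lambda_i,\mu_i>0$. There is one special letter $*$, and there are $m$ regular letters $0,\dots,m-1$. The regular letters share the values $\lambda_0,\mu_0,P_0$, and $m\mu_0<\lambda_0$.
- **(F2)** $D\subset\mathbb D$, and there is a single obstacle, a round disc $\Delta$ centred on the axis. The discs $A_i(1000\,\mathbb D)$ and the concentric enlargement $1000\,\Delta$ are pairwise disjoint and lie in $D$.
- **(F3)** If $x_0,s_0$ are the fixed points of $A_0,b_0$, then $e=(x_0,b_*(s_0))$ is $\theta$-pinched.

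**Proposition 7.** *After a small perturbation, $f$ has a $\theta$-flat system with $(\log m)/P_0>\operatorname{cap}(\mathfrak S)$. Its regular letters are distinct words in the regular letters of $\mathfrak S$. Its special letter contains $c$ exactly twice.*

*Proof.* We start from the system of Lemma 6.

**Step 1: making the regular letters homothetic.** Perturb so that all the maps are smooth and $A_1,b_2$ are affine near their fixed points. The local linearizing coordinates of these two contractions extend, by iteration, to all of $D$ and $I$. Since $A_1$ has non-real eigenvalues, we may assume that $A_1=Q$ is a linear similarity preserving orientation, and that $b_2$ is linear. This changes only the constant in (2).

Let $L$ be large, and put $k=\lceil4L/\log\Lambda\rceil$ and $l=k+L\le2L$. Consider the words
$$w=2^kv1^k,\qquad v\in\{3,\dots,n-1\}^L .$$
They form a code. With $y=2^kv$ and $y'=v1^k$, we have $A_w=A_yQ^k$ and $b_w=b_{y'}b_2^k$. Constants $C$ below do not depend on $L$.

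The chain rule and (2) give
$$\|D^2A_y\|\le C\sum_{j=1}^l(2\lambda)^{j-1}(2\lambda)^{2(l-j)}\le C(2\lambda)^l .$$
Choose $\rho=C(2\lambda)^k$ so that $Q^k(D)\subset\rho\mathbb D$. Since $(8\lambda)^k\le\Lambda^{-k/2}\le e^{-2L}$, on $2\rho\mathbb D$ we have
$$\|DA_y-DA_y(0)\|\le C\,4^L(8\lambda)^k(\lambda/2)^l=o\big((\lambda/2)^l\big). \tag{3}$$
As $\sigma<\lambda$, the same calculation gives $|b'_{y'}-b'_{y'}(0)|=o((\sigma/2)^l)$ for $|s|\le C(2\sigma)^k$.

By (2) and the pigeonhole principle in five real parameters, there is a set $\mathcal V$ of words $v$ with
$$\#\mathcal V\ge(n-3)^L(CL\,4^l)^{-5} \tag{4}$$
on which $DA_y(0)$ varies by at most $(\lambda/2)^l/L$ and $b'_{y'}(0)$ varies by at most $(\sigma/2)^l/L$. Let $J$ be one of these matrices $DA_y(0)$. For $v\in\mathcal V$, put
$$\tilde A_y(x)=A_y(x)+\chi(|x|/\rho)\big(A_y(0)+Jx-A_y(x)\big).$$
Define $\phi=\tilde A_yA_y^{-1}$ on the disjoint discs $A_y(D)$, and $\phi=\mathrm{id}$ elsewhere. By (2) and (3), $\phi\to\mathrm{id}$ in $C^1$ as $L\to\infty$.

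Replace $A_2$ by $\phi A_2$. In the composition $A_w$, only the outermost factor is affected, because $A_{2^jv}(D)$ misses the support of $\phi$ for $j<k$. Thus $A_w(x)=A_y(0)+JQ^kx$. In the same way, a small change of $b_1$ supported over the intervals $b_{y'}(I)$ makes all the $b_w$ affine with a common slope.

Let $R_\alpha$ be the rotation by $\alpha$. The trace of $J(R_\alpha Q)^k$ takes opposite values at $\alpha=0$ and $\alpha=\pi/k$, so it vanishes for some $\alpha$ in between. Replace $Q$ by $R_\alpha Q$; this does not affect $A_y$. By the Cayley–Hamilton theorem, the fourth power of the common linear part of the $A_w$ is now a positive scalar.

Induce on these words and $*$. Then choose four disjoint groups of $\lfloor\#\mathcal V/4\rfloor$ of the new regular letters. Induce again on $*$ and on the products of one letter from each group, in order. The resulting $m_1$ regular letters have common length $\ell=4(L+2k)$ in the letters of $\mathfrak S$. Their maps are homotheties with common ratios $\bar\lambda$ in $x$ and $\bar\mu$ in $s$.

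By (2) and (S0), for large $L$,
$$m_1\bar\lambda\le C(2n/\Lambda)^\ell<1,\qquad m_1\bar\mu/\bar\lambda\le C(4n\Lambda\sigma)^\ell<1. \tag{5}$$
By (4), and since $n<\Lambda$,
$$\liminf_{L\to\infty}\frac{\log(m_1-2)}{\ell}\ge\frac{\log(n-3)-10\log4}{1+8/\log\Lambda}>\log n-22>\log\frac nK. \tag{6}$$
Fix a large $L$. The symbols $k$ and $L$ are now free again.

**Step 2: making the special letter homothetic.** Choose two regular letters $a,a'$. Let $x'$ be the fixed point of $A_{a'}$ and $s'$ that of $b_a$. Perturb so that $A_*$ is affine near $x'$ and $A_*(x')$, and $b_*$ is affine near $s'$ and $b_*(s')$.

By Lemma 6(b), a linear change of $x$ makes $e_0=(x',b_*^2(s'))$ $\theta$-pinched. Indeed, choose the coordinates so that $Df^{-j_0}$ sends $\partial_u,\partial_t$ to orthonormal vectors, the second pointing along the orthogonal projection of $Df^{-j_0}\partial_s$ to their plane.

The map $A_*^2$ preserves orientation. So there is a smooth isotopy from the identity, supported in $\operatorname{int}A_*(D)$, whose endpoint $\psi$ makes $\psi A_*^2$ a translation near $x'$. Subdivide it to write $\psi=\psi_k\cdots\psi_1$, with the $\psi_j$ uniformly tending to the identity in $C^1$ as $k\to\infty$.

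Precompose $A_a$ with the map equal to $A_a^{j-1}\psi_jA_a^{1-j}$ on the disjoint discs $A_a^{j-1}A_*(D)$, $1\le j\le k$, and to the identity elsewhere. This perturbation is small because $A_a$ is a homothety. It turns $A_a^k$ into $A_a^k\psi$ on $A_*(D)$, and leaves $A_a^k$ unchanged on $A_i(D)$ for $i\neq a,*$.

Induce on the code of words $a^kv\,a'^k$, where $v={*}{*}$ or $v$ is a word of length $L$ in the other $m_1-2$ regular letters. The first choice is the new special letter. For large $k$ the following hold.

- All maps are homotheties. The $x$-ratio is $\bar\lambda^{2k}$ for the special letter and $\bar\lambda^{2k+L}$ for the regular ones.
- Every point of the special slab is $\theta$-pinched, since it is the image along $a'^k$ of a point close to $e_0$.
- All discs $A_w(D)$ are close to the fixed point of $A_a$. By (5), the sum of their ratios is at most $2\bar\lambda^{2k}$.
- Round discs of radius $1000\operatorname{diam}A_w(D)$, centred at any points of the $A_w(D)$, are pairwise disjoint. Indeed, they lie in the disjoint sets $A_{a^kv}(D)$, because $A_{a^kv}$ is a homothety on a fixed neighbourhood of $x'$.

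Fix such a $k$ and take $L$ much larger. By (5) and (6), the $m=(m_1-2)^L$ regular letters satisfy $m\mu_0<\lambda_0$ and $(\log m)/P_0>\operatorname{cap}(\mathfrak S)$.

**Step 3: moving the discs to the axis.** Put the origin at the fixed point of the new $A_*$, and rescale so that $\operatorname{diam}D=1$. Then $D\subset\mathbb D$, and $D$ contains a round disc about $0$ whose radius is bounded below independently of $k$.

The sum of the ratios is very small. So there is room on the axis, away from the present positions, for all the regular discs $A_i(\mathbb D)$ with disjoint $1000$-fold enlargements. Translate them there one at a time, leaving $A_*(\mathbb D)$ in place. This is possible because the moving disc is no larger than any other, and the triple enlargements of the others are disjoint round discs, which do not separate.

Extend this motion to an ambient isotopy. Continue it, fixing neighbourhoods of the moved discs, until all the obstacles lie in one small round disc $\Delta$ on the axis, as in (F2). We obtain an isotopy $\Theta_\tau$, $0\le\tau\le1$, starting at the identity, supported in $\operatorname{int}D$, and equal to a translation near each $A_i(D)$. Put $A_i^\tau=\Theta_\tau A_i$.

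We now realize this isotopy by a small perturbation and a change of chart. Let $q$ be large, and put $\tau_j=\min(j/q,1)$. Let $G$ be the closure of $D\setminus\bigcup A_i^1(D)$. For each word $w=w_1\dots w_j$, define $H$ on $A_w^1(G)$ by
$$H=A_{w_1}^{\tau_0}\cdots A_{w_j}^{\tau_{j-1}}\circ\Theta_{\tau_j}\Theta_1^{-1}\circ(A_w^1)^{-1}.$$
These formulas agree near common boundaries. On a disc $A_w^1(D)$ with $|w|=q$, they all give the same translation, and we use it on the whole disc. Thus $H$ is a diffeomorphism of $D$.

Put $\tilde A_i=HA_i^1H^{-1}$. On $\partial D$ we have $\tilde A_i=A_i$. At the point $HA_w^1(x)$, with $x\in G$ and $|w|=j$,
$$D\tilde A_i=\lambda_i\,D(\Theta_{\tau_{j+1}}\Theta_1^{-1})(x)\,\big[D(\Theta_{\tau_j}\Theta_1^{-1})(x)\big]^{-1}.$$
Hence $\tilde A_i\to A_i$ in $C^1$ as $q\to\infty$.

Perturb the $A_i$ to the $\tilde A_i$, and use $H^{-1}(x)$ as the new coordinate. The maps become the $A_i^1$. The obstacles lie in $\Delta$, because $H^{-1}=\Theta_1$ on them. So (F1) and (F2) hold. Finally, $H$ is a translation near $x_0$ and the whole special slab is still pinched in the old chart, which gives (F3). ∎

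## 6. Ejecting a seed from a flat system

**Proposition 8.** *There are absolute constants $\theta_0\in(0,1)$ and $C_0$ with the following property. Let $f$ have a $\theta$-flat system with $\theta<\theta_0$. Let $0<h_1<h_2<(\log m)/P_0$ and $\eta>0$. Then there is a diffeomorphism $g$, with $gf^{-1}$ at $C^1$-distance at most $C_0\theta$ from the identity, having a seed $\mathfrak S'$ such that:*

- *(a) $h_1<\operatorname{cap}(\mathfrak S')<h_2$ and $P'>1/\eta$.*
- *(b) The letters of $\mathfrak S'$ are distinct words $w$ of the flat system, of total time $P'$. They are permutations of one another, and each contains $*$ once, at the end.*
- *(c) For $0\le j<P'$, the set $g^j(V_w')$ lies within $\eta$ of $f^j(z_w)$, where $z_w$ is the periodic point of the flat system with itinerary $w$.*

*Proof.* We choose $k$ large and then $L$ large. In this proof $\Lambda$ and $\sigma$ are the parameters of the new seed.

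**Step 1: words and coordinates.** Fix $h\in(h_1,h_2)$. At least $m^L/(L+1)^m$ words $v$ of $L$ regular letters are permutations of one another. Choose $\nu=\lfloor e^{hP_0L}\rfloor$ of them, and let $\mathcal W$ be the set of the corresponding words
$$w=0^kv\,0^k* .$$
They have a common time $P'$, a common $x$-ratio $1/\Lambda$ and a common $s$-ratio $\sigma$. We have $m\lambda_0<1$ by (F2) and $m\mu_0<\lambda_0$ by (F1). So, as $L\to\infty$,
$$\nu\to\infty,\qquad \nu/\Lambda\to0,\qquad \nu\Lambda\sigma\to0,\qquad (\log\nu)/P'\to h. \tag{7}$$

Move the origin to $e$. Take $r=8\lambda_0^k$ as the unit of $x$ and $r\kappa_2/\kappa_1$ as the unit of $s$. The symbols $\mathbb D,D,\Delta$ keep denoting the same sets. In the new coordinates the pinching holds with $\kappa_1=\kappa_2$, and
$$A_0^k(\mathbb D)\subset\{|x|\le\tfrac14\},\qquad \{|x|\le100\}\subset A_0^k(1000\,\mathbb D). \tag{8}$$
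On the tube of $w$, the map $f^{P'}$ is
$$G_w(u,t,s)=\big(\Lambda(u-u_w),\ \Lambda t,\ s_w+\sigma s\big).$$
Here $|u_w|\le1/4$ because $w$ begins with $0^k$. Since $w$ ends with $0^k*$, we have $|s_w|=O((\mu_0/\lambda_0)^k)$, so $|s_w|\le1/10$ for large $k$.

List the words so that $s_w$ increases. For the $i$-th word, put
$$d_w=\frac{i}{10\nu},\qquad \tau_w=s_w+d_w,\qquad U_w=u_w+[-3/\Lambda,3/\Lambda].$$
Then $|\tau_w|\le1/5$, and consecutive $\tau_w$ differ by at least $1/(10\nu)$.

**Step 2: the ribbon.** A *prefix* will mean a prefix of one of the words $w0^k$, $w\in\mathcal W$. The *good discs* are the $A_{w0^k}(\mathbb D)$. The *bad discs* are the $A_y(\Delta)$ and $A_{yi}(\mathbb D)$, where $y$ is a proper prefix with $|y|\ge k$ and $yi$ is not a prefix.

All these discs are round and centred on the axis. By (F2), their $1000$-fold enlargements are pairwise disjoint and lie in $A_0^k(D)$. The bad discs have radii at least $\rho_0/\Lambda$, where $\rho_0\in(0,1)$ depends only on the flat system. Put
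$$\beta=\frac{\rho_0}{1000\,\nu},\qquad \alpha=\frac\beta\Lambda,\qquad \varepsilon=\frac\sigma\alpha .$$
By (7), both $\beta$ and $\varepsilon$ tend to zero as $L\to\infty$.

Let $\gamma(u)$ be the sum of the following bumps:

- $2\rho\,\chi((u-p)/\rho)$ for each bad disc, with centre $(p,0)$ and radius $\rho$;
- $(d_w/\Lambda)\,\chi(\Lambda(u-u_w)/3)$ for each $w\in\mathcal W$.

Their supports are disjoint, by (8) and the disjointness of the enlargements. So $0\le\gamma\le1/100$, the derivative $\gamma'$ is bounded by an absolute constant, and $\gamma=d_w/\Lambda$ on $U_w$. Introduce coordinates $(u,\hat t,\hat s)$ and a *ribbon* $R$ by
$$\hat t=\frac{t-\gamma(u)}\alpha,\qquad \hat s=s+\gamma(u),\qquad R=\{|u|\le4,\ |\hat t|\le6,\ |\hat s|\le1\}.$$
Since $6\alpha<\rho_0/\Lambda$, the $x$-projection of $R$ misses every bad disc.

These coordinates are the chart of the new seed. Label three words of $\mathcal W$ by $+,-,c$ and the others by $1,\dots,\nu-3$. This defines the intervals $T_w$ and the boxes $V'_w\subset B'\subset R$. Condition (S0) and conclusion (a) follow from (7).

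**Step 3: the shear.** For auxiliary $i$, modify $\zeta_i$ outside a neighbourhood of $T_i$ to a fixed smooth function on $\mathbb R$ with bounded derivative, with $|\zeta_i|\le5$ everywhere and $|\zeta_i|\ge2.1$ outside $\operatorname{int}T_i$. Fix also a smooth nondecreasing $\zeta_0$ with bounded derivative, equal to the identity on $[-4,4]$, with $|\zeta_0|\le5$. Put
$$\xi_w(y)=\begin{cases}\alpha\,\zeta_0(y/\alpha)&\text{if $w$ has a regular label,}\\ \alpha\,\zeta_i(y/\beta)&\text{if $w$ has the auxiliary label $i$,}\end{cases}$$
and
$$\Psi(\tau)=\tau-s_w-\xi_w(\tau-\tau_w)\qquad\text{for }|\tau-\tau_w|\le7\beta .$$

On each of these intervals, $|\Psi-d_w|\le12\beta$ and $\Psi'$ is bounded by an absolute constant. Consecutive intervals are at least $1/(10\nu)-14\beta$ apart. The values of $\Psi$ on them differ by at most $1/(10\nu)+24\beta$, which is less than twice that distance. So $\Psi$ extends smoothly to $\mathbb R$ with an absolute $C^1$ bound, independent of the number of words.

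Define
$$\varphi(u,t,s)=(u,t,s)+\big(\Psi(t+s)-\gamma(u)\big)\,\chi(u/4)\,\chi(t+s)\,\chi(\vartheta s)\,(0,-1,1).$$
In the coordinates $(u,\tau,y)=(u,t+s,\vartheta s)$, it fixes $u$ and $\tau$ and acts by
$$y\mapsto y+\vartheta\big(\Psi(\tau)-\gamma(u)\big)\chi(u/4)\chi(\tau)\chi(y).$$
In these coordinates $\varphi$ is $O(\theta)$-close to the identity in $C^1$, with an absolute constant. So it is a diffeomorphism if $\theta_0$ is small. It is supported in
$$O=\{|u|\le8,\ |\tau|\le2,\ |y|\le2\}\supset R .$$
As a subset of $M$, the set $O$ shrinks to $e$ when $k\to\infty$, independently of $L$.

The coordinate vectors $\partial_u,\partial_\tau,\partial_y$ are, up to a common factor, those in the definition of pinching. Let $j$ be the integer in that definition, and put $\varphi_i=f^{-i}\varphi f^i$. For large $k$, the derivative $Df^{-j}$ is nearly constant on $O$. Hence $\varphi_j$ is $O(\theta)$-close to the identity in the Riemannian $C^1$ distance, again with an absolute constant.

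The map $g=\varphi_jf$ is conjugate to $\tilde g=\varphi f$ by $\Phi=\varphi_j\cdots\varphi_1$, because $\varphi_if=f\varphi_{i+1}$. Moreover $\Phi\to\mathrm{id}$ in $C^0$ as $k\to\infty$. It therefore suffices to construct the seed for $\tilde g$ and transport it by $\Phi$.

Take $k$ so large that $O$ lies in both the tube of $0$ and the slab of $*$. By Lemma 1 we may also assume that $N$ is a trap of $\tilde g$ and that $E\times I$ escapes under $\tilde g$. By (M3), the map $\tilde g$ acts along each regular letter exactly as $f$ does. Along $*$ it acts as $f$ followed, at the very end, by $\varphi$.

**Step 4: the return map.** Take a point of $R$ with $u\in U_w$. It has $t=d_w/\Lambda+\alpha\hat t$ and $s=\hat s-d_w/\Lambda$, and by (8) it lies in the tube of $w$. Its image under $G_w$ has
$$\tau=\tau_w+\beta\hat t+\sigma s .$$
For large $L$ this is within $7\beta$ of $\tau_w$, and all three cut-offs in $\varphi$ equal $1$ there. Substituting the formula for $\Psi$, we find that $\tilde g^{P'}$ is given by
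$$u'=\Lambda(u-u_w),\qquad \hat t'=\frac{\xi_w(\beta\hat t+\sigma s)}{\alpha}-\varepsilon s,\qquad \hat s'=\tau_w+\beta\hat t+\sigma s-\alpha\hat t'. \tag{9}$$

If $w$ has a regular label, then $\hat t'=\zeta_0(\Lambda\hat t+\varepsilon s)-\varepsilon s$. On $V'_w$ this gives
$$\hat t'=\Lambda\hat t,\qquad \hat s'=(\tau_w-\sigma d_w/\Lambda)+\sigma\hat s .$$
This is the formula in (S2), with zero errors.

If $w$ has the auxiliary label $i$, then $\hat t'=\zeta_i(\hat t+\varepsilon s/\Lambda)-\varepsilon s$. Also $\hat s'-\tau_w\to0$ in $C^1$ as $L\to\infty$. So (S3) holds.

In both cases $V'_w$ is mapped into $\operatorname{int}B'$. Put $Z=R\cap\{|\hat t|\ge2\}$. The same formulas show:

> (†) A point of $R$ with $u\in U_w$ and $\hat t\notin\operatorname{int}T_w$ is mapped into $\operatorname{int}Z$.

**Step 5: the rest of the ribbon escapes.** First we show that every point of $O$ with $x\notin A_0^k(D)$ escapes to $N$. Let $i<k$ be maximal such that $x\in A_0^i(D)$. By (8), the $u$-coordinate of $x$ lies in the projection of $A_0^{i+1}(1000\,\mathbb D)$ to the axis. Disjoint discs centred on the axis have disjoint projections. So $A_0^{-i}(x)$ lies neither in $\Delta$ nor in the disc of any letter other than $0$. By maximality it is not in $A_0(D)$ either. Thus the point follows $0^i$ into $E\times I$, and escapes.

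Now take a point of $R$ with $u\notin\bigcup\operatorname{int}U_w$. We claim that it escapes to $N$. By the previous paragraph, we may assume $x\in A_0^k(D)$. Let $y$ be the longest prefix with $x\in A_y(D)$. It is a proper prefix, since the good discs lie over the sets $\operatorname{int}U_w$. There are two cases.

- Suppose that $y$ begins with some $w\in\mathcal W$ and that $G_w$ sends the point into $O$. The image has $|u|\ge3$, and $\varphi$ preserves both $O$ and $u$. By (8) and the previous paragraph, the point escapes.
- Otherwise the point follows $y$ without being affected by $\varphi$. Since $y$ is maximal and $x$ lies in no bad disc, it lands in $E\times I$, and escapes.

**Step 6: conclusion.** By Step 5 and (†), the set $N'=N\cup Z$ is a trap, and the closure of $B'\setminus\bigcup V'_w$ escapes to it. The boxes $V'_w$ miss $Z$. Their iterates at times $0,\dots,P'-1$ miss $N$, by (M3). Their iterates at times $1,\dots,P'-1$ miss $O\supset R$, because $*$ occurs only at the end of $w$. This proves (S1).

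Conclusion (b) holds by construction. For (c), the box $V'_w$ and the point $z_w$ are at bounded distance in the rescaled coordinates, both before and after applying $G_w$. The letters expand $x$ and contract $s$. So the distance in $M$ is $O(r)$ at the start of every letter, and hence at all times, uniformly in $L$. This gives (c) for large $k$, also after conjugating by $\Phi$.

Finally, the fixed point in $V'_1$ has derivative $\operatorname{diag}(\Lambda,\Lambda,\sigma)$. An arbitrarily small rotation near it makes the unstable eigenvalues non-real. All the other conditions are open. ∎

## 7. Proof of Theorem B, and existence of seeds

*Proof of Theorem B.* Choose $\theta$ so small that the perturbation of Proposition 8, applied to any diffeomorphism close enough to $f$, stays in the given neighbourhood and keeps $\mathfrak S$ a seed. Proposition 7 gives such a diffeomorphism $f_1$ with a $\theta$-flat system.

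The horseshoe $\Gamma_1$ of this system is transitive and shares a periodic orbit with $\Gamma(\mathfrak S)$. By upper semicontinuity of chain recurrence classes, $\Gamma_1\subset V$ if $f_1$ is close enough to $f$. Moreover $\Gamma_1$ is compact, and its orbits follow their words through the interiors of the boxes $V_i$.

Apply Proposition 8 to $f_1$ with a sufficiently small value of $\eta$. Part (a) gives the required capacity and period. Part (c) gives (R1), the bound on the mesh, and $\Omega(\mathfrak S')\subset V$. Part (b) gives (R2) and distinctness of the words.

Write the new words in the letters of $\mathfrak S$, and let $\ell$ be their length. Each contains $c$ exactly twice, at the same two positions, and these are less than $\ell/2$ apart when $P'$ is large. No nontrivial translation of $\mathbb Z/\ell\mathbb Z$ preserves such a pair. This gives (R3). ∎

**Lemma 9.** *For every $h_0>0$, every closed 3-manifold has a diffeomorphism isotopic to the identity with a seed of capacity greater than $h_0$.*

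*Proof.* Take $m>e^{h_0}$, $D=\mathbb D$ and $I=[-1,1]$. Choose $m+1$ homotheties $A_i$ of a common small ratio $\lambda_0$, and a disc $\Delta$, as in (F1) and (F2). Choose distinct $q_i\in(-1,1)$, and let $N=(2\mathbb D\setminus\operatorname{int}\mathbb D)\times I$.

Join consecutive discs $1.1\,\mathbb D\times\{q_i\}$ by half-twisted bands in $\operatorname{int}N$. After smoothing corners we obtain an embedded disc, in which all the horizontal discs have the same orientation. Parametrize it by $2\mathbb D$ so that the parametrization is $(A_i^{-1},q_i)$ near $A_i(\mathbb D)$.

Thicken it with a small thickness $\mu_0<\lambda_0/m$. This gives an orientation-preserving embedding of $2\mathbb D\times I$ into its interior. It equals $(A_i^{-1}(x),\mu_0s+q_i)$ on the tubes, and it maps everything else into $\operatorname{int}N$. By the disc theorem it extends to a diffeomorphism supported in a ball and isotopic to the identity.

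This diffeomorphism has a system satisfying (F1) and (F2), with all times equal to $1$. Choose a Riemannian metric in which $e$ is $\theta$-pinched with $j=0$, for some small $\theta$, and apply Proposition 8. ∎

## 8. Proof of Theorem A

**The residual set.** Let $\dim M=3$, and let $\mathcal U$ be the set of diffeomorphisms having a seed of capacity greater than $h_0$. It is open, and it is nonempty by Lemma 9. For seed data $\mathfrak S$, let $\mathcal O(\mathfrak S)$ be the open set of diffeomorphisms for which $\mathfrak S$ is a seed. Since $\mathrm{Diff}^1(M)$ is second countable, countably many sets $\mathcal O(\mathfrak S)$ with $\operatorname{cap}(\mathfrak S)>h_0$ cover $\mathcal U$.

Fix $\mathfrak S$ and rationals $0<h_1<h_2<\operatorname{cap}(\mathfrak S)$ and $\eta>0$. For each $\mathfrak S'$, consider the open set of diffeomorphisms for which $\mathfrak S'$ refines $\mathfrak S$ with the capacity, period and mesh of Theorem B. By that theorem, the union of these sets is dense in $\mathcal O(\mathfrak S)$. Countably many $\mathfrak S'$ give the same union; call them *children* of $\mathfrak S$.

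Close the initial countable family under taking children. Remove from $\mathcal U$ the countably many nowhere dense sets left uncovered by these unions, and call the result $\mathcal R$.

**The class.** Let $f\in\mathcal R$ and $h\in[0,h_0]$. We can choose seeds $\mathfrak S_0,\mathfrak S_1,\dots$ of $f$, each refining the previous one, with
$$\operatorname{cap}(\mathfrak S_k)\downarrow h,\qquad P_k\to\infty,\qquad \operatorname{mesh}(\mathfrak S_k)\to0 .$$
Let $\mathcal P_k=\mathcal P(\mathfrak S_k)$ and $C=\bigcap_k\Omega(\mathfrak S_k)$. The set $C$ is nonempty, compact and invariant. It is a union of chain recurrence classes by Lemma 2. It has no periodic point, since a period would be divisible by every $P_k$.

By (R2), each orbit in $C$ splits into blocks of length $P_{k+1}$, and all blocks visit a given atom of $\mathcal P_k$ equally often. So the Birkhoff averages of the indicator of that atom converge uniformly to a constant, which is positive if the atom meets $C$. The atoms are clopen and their diameters tend to zero. Therefore $C$ is uniquely ergodic and minimal. In particular, it is a single aperiodic class.

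Let $\pi$ be the itinerary map of $\mathcal P_0$. By (R1), (R3) and distinctness of the words, the $\mathcal P_k$-itinerary and the $\mathcal P_{k+1}$-itinerary of a point of $\Omega(\mathfrak S_{k+1})$ determine each other. Hence $\pi$ is injective on $C$, and $C$ is conjugate to a subshift.

For the same reason, $X_k=\pi(\Omega(\mathfrak S_k))$ is conjugate to the subshift of $\mathcal P_k$-itineraries. All sequences of regular letters occur, so
$$\frac{\log n_k}{P_k}\le h_{\rm top}(X_k)\le\frac{\log(n_k+3)}{P_k}.$$
Both bounds tend to $h$. By compactness, $\pi(C)=\bigcap X_k$. The entropy of a decreasing intersection of subshifts is the limit of their entropies, because the set of words of each fixed length stabilizes. Thus $h_{\rm top}(f|_C)=h$.

**Higher dimensions.** Let $d=\dim M\ge4$, and embed $S^3\times\mathbb R^{d-3}$ in $M$. Take a smooth $f_0$ in the open set just constructed for $S^3$, isotopic to the identity. Using the isotopy, extend it to a diffeomorphism $f$ of $M$ equal to $(z,y)\mapsto(f_0(z),ay)$ near $S^3\times\{0\}$, with $a$ very large.

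Normally hyperbolic manifolds persist [HPS]. So for $g$ near $f$, the maximal invariant set near this sphere is a normally expanding sphere $S_g$. It is the graph of a $C^1$ function $\gamma_g$ on $S^3$, depending $C^1$-continuously on $g$. Projecting $g|_{S_g}$ defines a continuous map $g\mapsto\varrho(g)\in\mathrm{Diff}^1(S^3)$.

This map is open. Indeed, if $\psi\in\mathrm{Diff}^1(S^3)$ is close to the identity, then
$$(z,y)\mapsto\big(\psi(z),\ y-\gamma_g(z)+\gamma_g(\psi(z))\big)$$
preserves $S_g$. It can be cut off to a diffeomorphism $\hat\psi$ of $M$ close to the identity, and $\varrho(\hat\psi g)=\psi\varrho(g)$.

Preimages of residual sets under a continuous open map are residual. So for generic $g$ near $f$, the restriction $g|_{S_g}$ has the classes constructed above. Since $S_g$ is a repeller, they are chain recurrence classes of $g$. They carry the partially hyperbolic splitting $TS_g\oplus E^u$. ∎
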